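\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\wt}[1]{\langle #1 \rangle}
\newcommand{\Nd}{N_{Data}}
\newcommand{\Ua}{U^{(\alpha)}}
\newcommand{\Wa}{W^{(\alpha)}}
\newcommand{\pa}{\phi^{(\alpha)}}

\begin{document}

\title[Stable shock formation for general hyperbolic systems]
{Stable shock formation for general symmetrizable hyperbolic systems in several space dimensions}
\author{Claude}
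\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem for an arbitrary symmetrizable quasilinear hyperbolic system in $n\ge 2$ space dimensions. We prove that shock formation in a characteristic family of constant multiplicity is stable under all small perturbations of the data in a Sobolev space of high order. The unperturbed solution may be large and need not be symmetric, the family need not be the fastest one, and nothing is assumed about the coupling between families. For a family of intermediate speed, we require that the unperturbed solution not collapse a whole interval of characteristics at its first singularity. The perturbed solution stays regular in coordinates adapted to the characteristics, its Cartesian gradient blows up like $(T-t)^{-1}$ in the shock-forming eigenspace only, and $T$ is a Lipschitz function of the data. Earlier constructive results in several dimensions required the shock-forming variable to solve a wave equation or a transport equation. The new ingredients are \textbf{i)} a top-order energy estimate with anisotropic time weights, which needs no structure beyond symmetrizability, and \textbf{ii)} an interpolation argument that makes the low-order estimates one-dimensional.
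\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:INTRO}

Smooth solutions of quasilinear hyperbolic systems tend to form shocks: the solution stays bounded while its gradient becomes infinite in finite time. In one space dimension this is known to be a feature of the whole class of equations. John \cite{John} proved it for small data and all genuinely nonlinear strictly hyperbolic systems, and Anderson--Chaturvedi--Graham \cite{ACG} proved the stability of shocks formed by simple waves of any size. The one-dimensional theory rests on integration along characteristics. In several dimensions the corresponding estimates fail for most systems \cite{Rauch}, and one needs $L^2$ estimates that survive up to the singularity. Arguments by contradiction, such as that of Sideris \cite{Sideris}, avoid this task but do not identify the singularity.

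To our knowledge, every constructive result on stable shock formation in several dimensions depends on a special form of the equations. The shock-forming variable solves either a wave equation for a single Lorentzian metric, as in \cite{Alinhac99,Chr} and the subsequent work on compressible fluids, or a scalar transport equation, as in Speck's theorem \cite{Speck}. Moreover, the shock always forms in a family of extreme speed. In this article we remove both restrictions. Here is a very rough statement; see Theorem~\ref{T:ROUGH} for more detail and Theorem~\ref{T:MAIN} for the complete result.

\begin{theorem}[\textbf{Stable shock formation} (very rough version)]\label{T:VERYROUGH}
Consider any symmetrizable quasilinear hyperbolic system without source terms, in any number of space dimensions. Suppose that at one state, one of its characteristic speeds in the $x$ direction is simple and genuinely nonlinear. Then an open set of smooth data, with no symmetry, leads to a shock in that family. The solution stays bounded, the part of its gradient in the corresponding eigenspace blows up, and the rest of its gradient stays bounded. The speed need not be the largest or the smallest one.
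\end{theorem}

\begin{remark}[\textbf{Comparison with Speck's theorem}]\label{R:SPECK}
The main theorem of \cite{Speck} concerns the systems
\begin{equation}\label{E:SPECK}
L^\alpha(\Psi,v)\partial_\alpha\Psi=0,\qquad A^\alpha(\Psi,v)\partial_\alpha v=0,
\end{equation}
where $\Psi$ is a scalar, the $A^\alpha$ are symmetric, and $\Psi$ travels strictly faster than $v$. It shows that near a plane wave of small amplitude, $\partial\Psi$ blows up while $\partial v$ stays bounded. We obtain this conclusion without the block diagonal structure of \eqref{E:SPECK}, without the ordering of the speeds, without smallness of the amplitude, and near solutions that need not be plane waves. We also allow source terms.
\end{remark}

\begin{remark}[\textbf{Two applications}]
The theorem applies to the fast and the slow waves of ideal compressible magnetohydrodynamics (Remark~\ref{R:EXAMPLES}). It also gives stable shock formation for
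\[
\square_{g_1(\Psi_1,\Psi_2)}\Psi_1=0,\qquad \square_{g_2(\Psi_1,\Psi_2)}\Psi_2=0,\qquad g_1\ne g_2,
\]
in either wave (Corollary~\ref{C:WAVES}). This problem is singled out as open in the introduction of \cite{Speck}.
\end{remark}

\begin{remark}[\textbf{What we do not prove}]
The generality has a price. We use a large number of derivatives that depends on the system, whereas about $n+5$ suffice for \eqref{E:SPECK} in \cite{Speck}. Our smallness threshold depends on high norms of the unperturbed solution. We pose data on a whole time slice, rather than partly on a characteristic. We stop at the first blowup time and do not describe the maximal development. We do not treat the dispersive small-data regime.
\end{remark}

\subsection{Paper outline}
\begin{itemize}
\item Sects.~\ref{S:SETUP}--\ref{S:IDENTITIES} contain the equations, the geometric constructions and the energy identities.
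\item Sect.~\ref{S:BOOT} fixes the number of derivatives, the data and the bootstrap assumptions.
\item Sects.~\ref{S:POINTWISE} and \ref{S:ENERGY} contain the pointwise estimates and the energy estimates.
\item Sect.~\ref{S:CONT} records a continuation criterion.
\item Sect.~\ref{S:MAIN} contains the main theorem and its applications.
\end{itemize}

\subsection{A more precise statement of the main results}
We work on $\Sigma=\R\times\T^{n-1}$, with coordinates $x\in\R$ and $y\in\T^{n-1}$. We write $D_t,D_x,D_j$ for the Cartesian partial derivatives and study
\begin{equation}\label{E:SYSTEM}
D_tU+A(U)D_xU+B^j(U)D_jU=F(U).
\end{equation}
The most concrete case of our result is the following.

\begin{theorem}[\textbf{Stable shock formation} (rough version)]\label{T:ROUGH}\

\noindent\underline{\textbf{Assumptions}}: The system \eqref{E:SYSTEM} is symmetrizable. The profile $\bar U(u)$ is smooth, constant near $\pm\infty$, and satisfies $F(\bar U)=0$ and $A(\bar U)\bar U'=\Lambda\bar U'$, where $\Lambda(u)$ is a continuous simple eigenvalue of $A(\bar U(u))$. We have $\min\Lambda'<0$. Either $\Lambda$ is the largest or the smallest eigenvalue, or $\Lambda'$ is not equal to its minimum on any interval.

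\noindent\underline{\textbf{Conclusions}}: For smooth data at distance $\epsilon\ll1$ from $\bar U(x)$ in a suitable space $H^N(\Sigma)$, the solution has lifespan $T=|\min\Lambda'|^{-1}+O(\epsilon)$. There are characteristic hypersurfaces $x=\phi(t,u,y)$ such that, as functions of $(t,u,y)$, $U$ and $\phi$ stay $O(\epsilon)$-close in $C^k$ to $\bar U(u)$ and $u+t\Lambda(u)$ up to time $T$. The function $\mu=\partial_u\phi$ first vanishes at time $T$, and $|D_xU|$ is comparable to $1/\mu$ wherever $\mu$ is small.
\end{theorem}

In Theorem~\ref{T:MAIN}, the plane wave is replaced by any \emph{smooth shock} in the sense of Def.~\ref{D:SHOCK}.

\subsection{The main new ideas behind the proof}
Standard theory carries the perturbed solution to within a short time $\delta$ of the singularity. Let $\omega\lesssim\delta$ denote, roughly, the time that remains. The rest of the argument has two parts.

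\begin{itemize}
\item (\textbf{Anisotropic weights at top order}) Differentiating the system in the coordinates $(t,u,y)$ seems to cost one derivative of $\phi$. Alinhac's good unknown removes this loss for any system, but it introduces coefficients of size $1/\omega$. We attach the weights $\omega^{25/24}$, $\omega^{14/24}$, $\omega^{15/24}$ to $\partial_t$, $\partial_u$, $\partial_y$. With this choice, each commutator term is either integrable in time or dominated by the damping that the weights produce. The net damping grows linearly with the number of derivatives, so at high order it overcomes the fixed singular coefficients. The order of the speeds plays no role here.
\item (\textbf{One-dimensional estimates at low order}) The top-order estimate allows large growth, but it shows that each $y$-derivative costs only $\omega^{-5/8}$. By interpolation, at low order a $y$-derivative costs at most $\omega^{-2/3}$, which is integrable. We can therefore treat all $y$-derivatives as source terms. This permits multipliers that do not symmetrize the $B^j$, and such multipliers are what we need for intermediate speeds.
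\end{itemize}

\subsection{Connections to prior work}

\subsubsection{Results in one spatial dimension}
Lax \cite{Lax} treated $2\times2$ systems and John \cite{John} treated larger ones; see also the sharper account in \cite{CP}. We use John's idea of splitting the gradient into eigencomponents. An--Chen--Yin \cite{ACY} proved shock formation for magnetohydrodynamics in plane symmetry. The closest one-dimensional result is \cite{ACG}, which proves the stability of large simple waves. The distinction between extreme speeds, which need no further hypothesis, and intermediate speeds, which need a mild nondegeneracy condition, appears there. Theorem~\ref{T:ROUGH} is a multidimensional counterpart of that stability theorem.

\subsubsection{Results in more than one spatial dimension}
Alinhac introduced the formulation of geometric blowup that we use \cite{Alinhac95}, and he proved shock formation for scalar quasilinear wave equations under a nondegeneracy condition \cite{Alinhac99}. The good unknown comes from his work on rarefaction waves \cite{Alinhac89}. Christodoulou \cite{Chr} gave a sharp theory for irrotational fluids. From it we take the role of $\mu$, and the principle that singular top-order estimates can coexist with regular low-order ones. Perturbations of simple plane waves were studied in \cite{SHLW}, and with vorticity and entropy by Luk--Speck \cite{LS18,LS24}. Buckmaster--Shkoller--Vicol \cite{BSV} treated the Euler equations in self-similar variables. The damping that we obtain from time weights is analogous to the high-order damping in their energy estimates.

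Later work on the Euler equations describes parts of the maximal development \cite{AS22,SV,AS26} and shows that small, compactly supported, irrotational perturbations of a constant state always form shocks \cite{KWYY}. Those results go further than ours for that system. For other systems with several speeds, the closest results are \cite{Speck} and \cite{Speck2}. The latter treats two wave equations, with a shock in the faster wave, whose metric does not depend on the slower wave. The use of an estimate without a $\mu$ weight for the regular variables, which is central in \cite{Speck,Speck2}, reappears in our Prop.~\ref{P:LOW}.

\subsection{Notation and conventions for constants}
Repeated indices $j=1,\dots,n-1$ are summed. The symbols $\partial_t,\partial_u,\partial_j$, and the subscripts $t,u,j$ on $U,\phi,\mu,M$, denote derivatives in the geometric coordinates $(t,u,y)$. We write $DU$ for the Cartesian spacetime gradient. Integrals $\int$ and the $L^2$ norm $\|\cdot\|$ are taken over $\Sigma$ at fixed $t$ with respect to $du\,dy$. Constants $C$, and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$, may depend on the system, the unperturbed solution and the number of derivatives. In Sects.~\ref{S:BOOT}--\ref{S:ENERGY} they do not depend on the perturbation or on the parameters $\delta,\epsilon_0,t_1,\tau$ introduced there. Constants $C_\star$ depend only on $n$, the system, and the quantities $\mathcal K$ and $G$ of Subsect.~\ref{SS:REFERENCE}. In particular, \emph{$C_\star$ does not depend on the number of derivatives}.

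\section{Setup of the problem}\label{S:SETUP}

\subsection{The equations}
In \eqref{E:SYSTEM}, $U$ takes values in an open set $\mathcal U\subset\R^m$, on which $A,B^j,F$ are smooth. We assume that there is a smooth, symmetric, positive definite matrix $S(U)$ such that $SA$ and the $SB^j$ are symmetric.

\subsection{The shock-forming family}
We fix an open set $\mathcal O\subset\mathcal U\times\R^{n-1}$ and a smooth function $\lambda(U,p)$ on $\mathcal O$ that is an eigenvalue of constant multiplicity of $A(U)-p_jB^j(U)$. The other eigenvalues may cross each other. We call $\lambda$ \emph{extreme} if it is the largest eigenvalue throughout $\mathcal O$, or the smallest throughout $\mathcal O$. Set
\[
M:=A-p_jB^j-\lambda I .
\]
Let $\Pi(U,p)$ be the $S$-orthogonal projection onto $\ker M$, and let $\Pi^\perp:=I-\Pi$. Then $\Pi$ is smooth, $M\Pi=\Pi M=0$, and $SM$ and $S\Pi$ are symmetric. Put $\varsigma:=-1$ if $\lambda$ is the largest eigenvalue and $\varsigma:=1$ otherwise. The matrix
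\[
\Mt:=M+\varsigma\Pi
\]
is invertible and $S\Mt$ is symmetric. If $\lambda$ is extreme, then $\varsigma S\Mt$ is positive definite.

\section{Geometric constructions}\label{S:GEOMETRY}

\subsection{The geometric coordinates}
Given a real function $\phi(t,u,y)$, define
\[
\Upsilon(t,u,y):=(t,\phi(t,u,y),y),\qquad \mu:=\phi_u,\qquad p:=\nabla_y\phi .
\]
When $\mu$ lies between two positive constants, $\Upsilon$ is a diffeomorphism, and we identify $U$ with $U\circ\Upsilon$. Then
\begin{equation}\label{E:CARTESIAN}
D_x=\mu^{-1}\partial_u,\qquad D_t=\partial_t-\phi_tD_x,\qquad D_j=\partial_j-p_jD_x,\qquad dx\,dy=\mu\,du\,dy .
\end{equation}
We collect the first derivatives in the array
\[
J:=(U,\,U_t,\,U_u,\,\nabla_yU,\,\phi_t,\,\mu,\,p).
\]
Multiplying \eqref{E:SYSTEM} by $\mu$, and requiring the level sets of $u$ to be characteristic, we obtain
\begin{align}
\mathcal N(J)&:=\mu\,(U_t+B^jU_j-F)+(A-\phi_tI-p_jB^j)\,U_u=0,\label{E:GEO}\\
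\phi_t&=\lambda(U,p).\label{E:EIKONAL}
\end{align}
These equations still make sense where $\mu=0$.

\begin{definition}[\textbf{Regular solutions}]
A smooth solution $(U,\phi)$ of \eqref{E:GEO}--\eqref{E:EIKONAL} on $I\times\Sigma$, with $I$ an interval, is \emph{regular} if two conditions hold. First, all derivatives of $J$ of positive order belong to $C(I;L^2(\Sigma))$. Second, on each compact subinterval, $J$ is bounded and $(U,p)$ stays in a compact subset of $\mathcal O$. A regular solution is \emph{nonsingular} if $\inf\mu>0$ on each compact subinterval.
\end{definition}

\begin{definition}[\textbf{Smooth shocks}]\label{D:SHOCK}
A \emph{smooth shock} is a regular solution on a closed interval $[0,T]$ with the following properties.
\begin{itemize}
\item[(S1)] $\mu>0$ for $t<T$, and $\mu$ has a positive lower bound outside a compact subset of $[0,T]\times\Sigma$. The set $\mathcal B:=\{(u,y):\mu(T,u,y)=0\}$ is not empty.
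\item[(S2)] $\mu_t(T,\cdot)<0$ on $\mathcal B$.
\item[(S3)] Either $\lambda$ is extreme, or $\mathcal B$ contains no segment $[u_1,u_2]\times\{y\}$ with $u_1<u_2$.
\end{itemize}
\end{definition}

The second alternative in (S3) says that $\Upsilon$ is still injective at time $T$.

\subsection{Decomposition of the gradient}
For a nonsingular solution, set
\[
V:=D_xU,\qquad a:=\Pi U_u,\qquad z:=\Pi^\perp V,\qquad q:=(U,p,\mu,a),\qquad w:=(q,z).
\]
Call an expression \emph{tame} if it has the form
\[
f(w)+f^j(w)\,\partial_jq+\mu\,\tilde f^j(w)\,\partial_jz
\]
with smooth coefficients. The factor $\mu$ in the last term will be important. Tame expressions can be added, and multiplied by smooth functions of $w$.

\begin{lemma}[\textbf{A one-dimensional system with tame sources}]\label{L:TAME}
The array $w$ is a smooth function of $J$, and $J$ is a smooth function of $(w,\nabla_yU)$. The expressions $\partial_tq$ and $\mu\partial_tz+\Mt\partial_uz$ are tame.
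\end{lemma}

\begin{proof}
We have $U_u=a+\mu z$ and $Ma=0$. Hence \eqref{E:GEO}--\eqref{E:EIKONAL} give
\begin{equation}\label{E:Z}
U_t+B^jU_j-F+Mz=0,\qquad\text{that is,}\qquad z=-\Mt^{-1}(U_t+B^jU_j-F).
\end{equation}
This proves the first sentence and shows that $U_t$ is tame. So are $\partial_tp=\nabla_y[\lambda(U,p)]$ and $\partial_up=\nabla_y\mu$. Therefore the $t$- and $u$-derivatives of any smooth function of $(U,p)$ are tame. In particular, $\mu_t=\partial_u[\lambda(U,p)]$ is tame. Differentiating \eqref{E:Z} in $u$ gives
\[
\partial_tU_u+M\partial_uz=R:=-B^j\partial_j(a+\mu z)-(\partial_uB^j)U_j+\partial_uF-M_uz .
\]
Since $\partial_uB^j$ is a function of $w$ alone, $R$ is tame. Applying $\Pi$, we find that $\partial_ta=\Pi R+(\partial_t\Pi)U_u$ is tame. Next, $\mu\partial_tz+M\partial_uz=R-\partial_ta-\mu_tz$ is tame. Finally, $\Pi z=0$, so $\Pi\partial_uz=-(\partial_u\Pi)z$ is tame.
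\end{proof}

\subsection{The good unknown}
Define
\begin{gather*}
\mathcal L:=D_t+AD_x+B^jD_j,\qquad L:=\partial_t-\lambda_{p_j}\partial_j,\\
\mathcal Cf:=(dA\cdot f)D_xU+(dB^j\cdot f)D_jU-dF\cdot f .
\end{gather*}
The following identity is due to Alinhac \cite{Alinhac89}.

\begin{lemma}[\textbf{The linearized equation}]\label{L:GOOD}
Let $(U,\phi)$ be a nonsingular solution, and let $\dot J$ be the array built from any smooth pair $(\dot U,\dot\phi)$. Then
\[
\mathcal N'(J)\dot J=\mu\,(\mathcal L+\mathcal C)(\dot U-V\dot\phi).
\]
\end{lemma}

\begin{proof}
Put $\dot W:=\dot U-V\dot\phi$, and let $D_i$ be any Cartesian derivative. By \eqref{E:CARTESIAN}, the variation of $D_iU$ is
\[
D_i\dot U-VD_i\dot\phi=D_i\dot W+\dot\phi\,D_xD_iU .
\]
The variation of $A(U)$ is $dA\cdot\dot W+\dot\phi\,D_x[A(U)]$, and likewise for $B^j$ and $F$. So the variation of $\mu^{-1}\mathcal N=\mathcal LU-F$ is $(\mathcal L+\mathcal C)\dot W+\dot\phi\,D_x(\mathcal LU-F)$. Now use $\mathcal N=0$.
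\end{proof}

\section{Energy identities}\label{S:IDENTITIES}

\begin{proposition}[\textbf{Energy identities}]\label{P:IDENTITIES}
Let $(U,\phi)$ be a nonsingular solution and let $f\in C^1(I;L^2)\cap C(I;H^1)$. For vector-valued and scalar $f$ respectively,
\begin{align}
\frac{d}{dt}\int\mu\langle Sf,f\rangle&=\int\mu\Big\{2\langle S\mathcal Lf,f\rangle+\big\langle[D_tS+D_x(SA)+D_j(SB^j)]f,f\big\rangle\Big\},\label{E:ID1}\\
\frac{d}{dt}\int\mu f^2&=\int\mu\Big\{2fLf+(\lambda_U\cdot V-\partial_j\lambda_{p_j})f^2\Big\}.\label{E:ID2}
\end{align}
Let $Q(t,u,y)$ be a bounded matrix, Lipschitz in $(t,u)$, with $Q$ and $Q\Mt$ symmetric. Then
\begin{equation}\label{E:ID3}
\frac{d}{dt}\int\mu\langle Qf,f\rangle=\int\Big\{2\langle Q(\mu\partial_t+\Mt\partial_u)f,f\rangle+\big\langle[\partial_t(\mu Q)+\partial_u(Q\Mt)]f,f\big\rangle\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
Identity \eqref{E:ID1} is the usual energy identity in Cartesian coordinates, since $\mu\,du\,dy=dx\,dy$. For \eqref{E:ID2}, integrate by parts in $y$ and use the $u$-derivative of \eqref{E:EIKONAL}, namely
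\begin{equation}\label{E:MU}
\mu_t=\lambda_U\cdot U_u+\lambda_{p_j}\mu_j .
\end{equation}
For \eqref{E:ID3}, integrate by parts in $u$.
\end{proof}

\section{The number of derivatives, the data, and the bootstrap assumptions}\label{S:BOOT}

\subsection{The unperturbed solution}\label{SS:REFERENCE}
Fix a smooth shock $(\bar U,\bar\phi)$ on $[0,\bar T]$, and denote its associated quantities by bars. Let $\bar U_0(x,y)$ be its Cartesian initial datum. Fix a compact set $\mathcal K\subset\mathcal O$ whose interior contains the closure of the range of $(\bar U,\bar p)$. Fix $G\ge1$ such that
\[
|\bar U_u|<G\,|\bar\mu_t|\qquad\text{on }\{\bar T\}\times\bar{\mathcal B}.
\]
By (S1), (S2) and compactness, there is $\kappa>0$ such that at time $\bar T$,
\begin{equation}\label{E:KAPPA}
\bar\mu\le2\kappa\quad\Longrightarrow\quad\bar\mu_t\le-2\kappa\ \text{ and }\ |\bar U_u|\le G|\bar\mu_t| .
\end{equation}

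\subsection{The weights and the number of derivatives}
To prove Lipschitz dependence on the data, we let the solution depend on a parameter $\tau$. Multi-indices $\alpha$ refer to the variables $(t,u,y,\tau)$, and $e$ denotes one of these variables or the corresponding unit multi-index. All estimates are made at one fixed value of $\tau$. Set
\[
\theta:=\tfrac1{24},\qquad \nu_t:=1+\theta,\qquad \nu_u:=\tfrac12+2\theta,\qquad \nu_j:=\tfrac12+3\theta,\qquad \nu_\tau:=2,
\]
and $\wt\alpha:=\sum_e\nu_e\alpha_e$. Note that
\begin{equation}\label{E:WEIGHTS}
\wt\alpha\ge\nu_u|\alpha|\ge\tfrac12|\alpha|,\qquad \wt\alpha-\alpha_t\ge\theta|\alpha|,\qquad 2\nu_u-\nu_t=3\theta .
\end{equation}
Fix an integer $k\ge1$ and put $\gamma:=n+4$. With $C_\star$ the constant in \eqref{E:TOPONE} below, choose an integer $k_0$ and define $s$ and $N$ by
\begin{equation}\label{E:NUMBERS}
k_0\ge2\gamma+6,\qquad 2\theta k_0\ge C_\star+2\gamma,\qquad s:=2(k_0+k+n)+6,\qquad N:=49s+1 .
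\end{equation}

\subsection{The data}
Let $\delta>0$ be small and put $t_0:=\bar T-\delta$. We consider the data
\begin{equation}\label{E:DATA}
U|_{t=0}=U_0+\tau g,\qquad \phi|_{t=0}=\bar\phi|_{t=0},\qquad |\tau|\le1,
\end{equation}
where $U_0-\bar U_0$ and $g$ are functions of $(x,y)$ in $H^\infty(\Sigma)=\bigcap_rH^r(\Sigma)$.

\begin{lemma}[\textbf{Local existence and Cauchy stability}]\label{L:LOCAL}
There is an integer $\Nd$, depending only on $N$ and $n$, with the following property. For each $\delta\in(0,\bar T)$ there is $\epsilon_0>0$ such that if
\[
\|U_0-\bar U_0\|_{H^{\Nd}}\le\epsilon_0,\qquad\|g\|_{H^{\Nd}}\le2\epsilon_0,
\]
then \eqref{E:DATA} launches a unique nonsingular solution on a maximal interval containing $[0,t_0]$. The solution is smooth in $\tau$, and its $\tau$-derivatives are smooth in $t$ with values in $H^\infty$. On $[0,t_0]$ we have $\mu\ge\bar\mu/2$ and
\begin{equation}\label{E:CAUCHY}
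\sum_{|\alpha|\le N+1}\big\|\partial^\alpha(U-\bar U,\ \phi-\bar\phi)\big\|\le\delta .
\end{equation}
\end{lemma}

\begin{proof}
This is standard local theory. View $u$ as a function of $(t,x,y)$, and let $\nabla$ be the Cartesian spatial gradient. Put $\xi=(\xi_0,\xi'):=\nabla u=\mu^{-1}(1,-p)$. Equation \eqref{E:EIKONAL} reads
\[
D_tu+H(U,\xi)=0,\qquad H(U,\xi):=\xi_0\,\lambda(U,-\xi'/\xi_0).
\]
Differentiating this equation and \eqref{E:SYSTEM} once in space gives a symmetrizable hyperbolic system for $(U,\nabla U,\xi)$. Its principal part is block diagonal, with blocks $\mathcal L$ and $D_t+H_\xi\cdot\nabla$. For such systems, smooth solutions exist locally and are unique. They continue as long as they stay Lipschitz and remain in a compact subset of the state space, and they depend continuously on the data in $H^r$ for $r>n/2+1$ \cite{Kato,Majda}. We apply this to the difference between the unknown and its initial value, and recover $u$ by integrating $H$ in time.

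The $\tau$-derivatives solve linear symmetrizable hyperbolic systems, and they tend to zero with $g$. Since $\bar\mu$ lies between positive constants on $[0,t_0]$, the estimates transfer to the geometric coordinates by composition.
\end{proof}

We will choose $\delta$ small, depending on the unperturbed solution and on $k$, and then take $\epsilon_0$ from Lemma~\ref{L:LOCAL}.

\subsection{Bootstrap assumptions}
Let $t_1>t_0$. We assume that the solution is nonsingular on $[0,t_1]$, and that for $t\in[t_0,t_1]$,
\begin{equation}\label{E:BA}\tag{BA}
(U,p)\in\mathcal K,\qquad\sum_{|\alpha|\le s-2}\|\partial^\alpha J(t)-\partial^\alpha J(t_0)\|\le1 .
\end{equation}
From \eqref{E:CAUCHY}, \eqref{E:BA} and the embedding $H^n(\Sigma)\subset L^\infty(\Sigma)$, we obtain
\begin{equation}\label{E:LOWBOUNDS}
\|\partial^\alpha J\|\lesssim1\quad(1\le|\alpha|\le s-2),\qquad|\partial^\alpha J|\lesssim1\quad(|\alpha|\le s-n-2).
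\end{equation}
The same bounds hold for any smooth function of $J$, such as $w$. By \eqref{E:NUMBERS}, the number $s-n-2$ is at least as large as each of $k_0$, $k+1$ and $(s+2)/2$. In Sects.~\ref{S:POINTWISE}--\ref{S:ENERGY} we assume \eqref{E:BA}, work on $[t_0,t_1]$, and take $\delta$ small without further comment.

\section{Pointwise estimates}\label{S:POINTWISE}

\subsection{Estimates tied to the vanishing of \texorpdfstring{$\mu$}{mu}}

\begin{lemma}[\textbf{The bootstrap interval is short}]\label{L:SHORT}
We have $t_1-t_0\lesssim\delta$ and
\begin{equation}\label{E:CLOSE}
|\partial^\alpha J(t,u,y)-\partial^\alpha\bar J(\bar T,u,y)|\lesssim\delta\qquad(|\alpha|\le k).
\end{equation}
Moreover,
\begin{equation}\label{E:SIGN}
\mu\le\kappa\quad\Longrightarrow\quad\mu_t\le-\kappa\ \text{ and }\ |U_u|\le2G|\mu_t| .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:CAUCHY} and the regularity of $\bar J$, \eqref{E:CLOSE} holds at $t=t_0$. Fix $P\in\bar{\mathcal B}$. Since $|\mu_{tt}|\lesssim1$, \eqref{E:KAPPA} gives
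\[
0<\mu(t,P)\le C\delta-\kappa(t-t_0)+C(t-t_0)^2 .
\]
The right side is negative at $t-t_0=2(C+1)\delta/\kappa$, so $t_1-t_0\lesssim\delta$. Now \eqref{E:CLOSE} follows from \eqref{E:LOWBOUNDS} by integration in time, and \eqref{E:SIGN} follows from \eqref{E:CLOSE} and \eqref{E:KAPPA}.
\end{proof}

\begin{definition}[\textbf{The time weight}]
Let $\sigma$ be the infimum of $\mu/|\mu_t|$ over the points at time $t_1$ where $\mu_t<0$, and set
\[
\omega(t):=t_1-t+\sigma .
\]
\end{definition}

We have $\sigma>0$ because $\inf\mu(t_1)>0$, and $\sigma\lesssim\delta$ by evaluation at a point of $\bar{\mathcal B}$. Thus $0<\omega\lesssim\delta$ and $\omega'=-1$.

\begin{lemma}[\textbf{Comparison of $\mu$ and $\omega$}]\label{L:OMEGA}
The following estimates hold:
\begin{gather}
\mu\gtrsim\omega,\qquad\frac{\omega|\mu_t|}{\mu}\le1+C\omega,\qquad\omega|V|\le3G,\label{E:OMEGA}\\
|\nabla_{u,y}\mu|\lesssim\mu^{1/2},\qquad\frac{|\nabla_{u,y}\mu|}{\mu}\lesssim\omega^{-1/2}.\label{E:GLAESER}
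\end{gather}
\end{lemma}

\begin{proof}
By the definition of $\sigma$, we have $\mu+\omega\mu_t\ge0$ at time $t_1$. Since $\partial_t(\mu+\omega\mu_t)=\omega\mu_{tt}$, it follows that
\[
-\omega\mu_t\le\mu+C\omega^2 .
\]
Where $\mu\le\kappa$, this and \eqref{E:SIGN} give $\mu\ge\kappa\omega/2$, then $\omega|\mu_t|/\mu\le1+C\omega$, and then $\omega|V|\le2G(1+C\omega)$. Where $\mu\ge\kappa$, \eqref{E:OMEGA} follows from \eqref{E:LOWBOUNDS}.

The first bound in \eqref{E:GLAESER} is Glaeser's inequality \cite{Glaeser}. For a unit vector $v$ and all $h\in\R$, Taylor's formula gives $0\le\mu+h\,v\cdot\nabla_{u,y}\mu+Ch^2$, and we minimize in $h$. The second bound then follows from $\mu\gtrsim\omega$.
\end{proof}

\subsection{Weighted derivatives}
Write $Z^\alpha f:=\omega^{\wt\alpha}\partial^\alpha f$, and define
\[
\Ua:=Z^\alpha U,\qquad\pa:=\omega^{-1}Z^\alpha\phi,\qquad\Wa:=\Ua-\omega V\pa=\omega^{\wt\alpha}(\partial^\alpha U-V\partial^\alpha\phi).
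\]
The top-order energy is
\[
E:=\sum_{k_0\le|\alpha|\le N}E_\alpha,\qquad E_\alpha:=\int\mu\Big\{\langle S\Wa,\Wa\rangle+|\pa|^2\Big\}.
\]
We measure error terms by the pointwise quantity $X\ge0$ given by
\[
X^2:=\sum_{k_0\le|\alpha|\le N}\big(|\Ua|^2+|\pa|^2\big)+\omega^{2\gamma}\sum_{1\le|\alpha|\le k_0}|\partial^\alpha J|^2 .
\]
By \eqref{E:OMEGA} and \eqref{E:LOWBOUNDS},
\begin{equation}\label{E:X}
|\Wa|\lesssim X\quad(k_0\le|\alpha|\le N),\qquad\omega\|X\|^2\lesssim\|\mu^{1/2}X\|^2\lesssim E+\omega^{2\gamma}.
\end{equation}
For $e\in\{t,u,j\}$ we have
\begin{equation}\label{E:SHIFT}
Z^\beta\partial_eU=\omega^{-\nu_e}U^{(\beta+e)},\qquad Z^\beta\partial_e\phi=\omega^{1-\nu_e}\phi^{(\beta+e)}.
\end{equation}
Consequently,
\begin{equation}\label{E:ZJ}
|Z^\beta J|\lesssim\omega^{-\nu_t}X,\qquad|Z^\beta(U,p)|\lesssim X\qquad(k_0-1\le|\beta|\le N-1).
\end{equation}
For $|\beta|=k_0-1$, \eqref{E:ZJ} uses the second sum in $X^2$ and the inequality $\wt\beta\ge\gamma$.

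In the rest of this section we make the auxiliary bootstrap assumption
\begin{equation}\label{E:AUX}\tag{AUX}
E\le\omega^{2\gamma}
\end{equation}
at the time under consideration. It is used only through the next lemma, and only for $|\beta|\le N/2$.

\begin{lemma}[\textbf{$L^\infty$ bounds for weighted derivatives}]\label{L:MID}
For $1\le|\beta|\le N-n-1$, we have $|Z^\beta J|\lesssim\omega^{\nu_u\min(|\beta|,2)}$.
\end{lemma}

\begin{proof}
For $|\beta|\le k_0$, use \eqref{E:LOWBOUNDS}. For larger $\beta$, use Sobolev embedding with $n$ spatial derivatives, each of weight less than $1$. By \eqref{E:ZJ}, \eqref{E:X} and \eqref{E:AUX},
\[
|Z^\beta J|\lesssim\omega^{-n-\nu_t}\|X\|\lesssim\omega^{\gamma-n-\nu_t-1/2}\le\omega^2 .\qedhere
\]
\end{proof}

\begin{lemma}[\textbf{The weighted chain rule}]\label{L:CHAIN}
Let $f$ be a smooth function of $J$. For $k_0-1\le|\beta|\le N-1$,
\begin{equation}\label{E:CHAIN1}
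Z^\beta[f(J)]=f'(J)Z^\beta J+O(\omega^{\nu_u-\nu_t}X).
\end{equation}
If $f$ depends only on $(U,p)$, then also $|Z^\beta[f(U,p)]|\lesssim X$. For $k_0\le|\alpha|\le N$,
\begin{equation}\label{E:CHAIN2}
Z^\alpha[f(J)]=f'(J)Z^\alpha J+\sum_e\alpha_e\,\omega^{\nu_e}\,\partial_e[f'(J)]\,Z^{\alpha-e}J+O(\omega^{3\theta}X).
\end{equation}
\end{lemma}

\begin{proof}
By the Fa\`a di Bruno formula, each left side is a sum of products $Z^{\beta_0}J\cdots Z^{\beta_r}J$ with bounded coefficients. Here $|\beta_0|\ge\dots\ge|\beta_r|\ge1$, and the $\beta_i$ add up to the given multi-index. Put $d:=|\beta_1|+\dots+|\beta_r|$. The terms with $d=0$ in \eqref{E:CHAIN1}, and with $d\le1$ in \eqref{E:CHAIN2}, are the displayed ones. Consider a product with $d\ge1$.

If $|\beta_0|<k_0$, then \eqref{E:LOWBOUNDS} bounds it by $C\omega^{(k_0-1)/2}|\partial^{\beta_0}J|\lesssim\omega^2X$.

If $|\beta_0|\ge k_0$, then $|\beta_0|\le N-1$ and $|\beta_i|\le N/2$ for $i\ge1$. By \eqref{E:ZJ} and Lemma~\ref{L:MID}, the product is $O(\omega^{\nu_u\min(d,2)-\nu_t}X)$. The factor $\omega^{-\nu_t}$ is absent when $f$ depends only on $(U,p)$. Since $2\nu_u-\nu_t=3\theta$, all the claims follow.
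\end{proof}

\subsection{The commuted equations}

\begin{proposition}[\textbf{The commuted equations at high order}]\label{P:COMMUTED}
For $k_0\le|\alpha|\le N$,
\begin{align}
L\pa&=-\frac{\wt\alpha-1}{\omega}\pa+\frac1\omega\lambda_U\cdot\Ua+O(\omega^{\theta-1}X),\label{E:PHIEQ}\\
(\mathcal L+\mathcal C)\Wa&=-\frac{\wt\alpha}{\omega}\Wa-\alpha_t\frac{\mu_t}{\mu}\Ua-\frac{\alpha_u}{\mu}M_u\Ua+O(\omega^{\theta-1}X).\label{E:WEQ}
\end{align}
Moreover,
\begin{align}
|\Ua-\Wa|&\lesssim\omega^\theta X&&\text{if }\alpha_t\ge1,\label{E:TTERM}\\
\mu^{-1}\big|\langle SM_u\Ua,\Wa\rangle\big|&\lesssim\omega^{\theta-1}X^2&&\text{if }\alpha_u\ge1.\label{E:UTERM}
\end{align}
\end{proposition}

\begin{proof}
\underline{\textbf{Proof of \eqref{E:PHIEQ}}}: Apply \eqref{E:CHAIN2} to the right side of \eqref{E:EIKONAL}. By \eqref{E:ZJ}, the sum over $e$ is $O(\omega^{\nu_u}X)$. Hence
\[
\omega^{\wt\alpha}L\partial^\alpha\phi=\lambda_U\cdot\Ua+O(\omega^{3\theta}X).
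\]
Divide by $\omega$ and use $L\omega=-1$.

\smallskip\noindent
\underline{\textbf{Proof of \eqref{E:WEQ}}}: Apply \eqref{E:CHAIN2} to $\mathcal N(J)=0$ and divide by $\mu$. By Lemma~\ref{L:GOOD}, the first term becomes $(\mathcal L+\mathcal C+\wt\alpha/\omega)\Wa$. The remainder is $O(\omega^{3\theta-1}X)$. To treat the sum over $e$, note that on the solution
\begin{equation}\label{E:NPRIME}
\frac{\partial\mathcal N}{\partial U_t}=\mu I,\qquad\frac{\partial\mathcal N}{\partial U_j}=\mu B^j,\qquad\frac{\partial\mathcal N}{\partial U_u}=M .
\end{equation}
We go through the components of $J$, using \eqref{E:LOWBOUNDS}, \eqref{E:SHIFT} and Lemma~\ref{L:OMEGA}. We omit the factor $\alpha_e$, and we write $U^{(\cdot)}$ for a weighted derivative of order $|\alpha|$.
\begin{itemize}
\item The component $U_t$ contributes $\mu^{-1}(\partial_e\mu)\,\omega^{\nu_e-\nu_t}U^{(\cdot)}$. For $e=t$ this is $(\mu_t/\mu)\Ua$, which appears in \eqref{E:WEQ}. For spatial $e$, \eqref{E:GLAESER} bounds it by $C\omega^{-1/2+\nu_u-\nu_t}X=C\omega^{\theta-1}X$. For $e=\tau$ it is $O(\omega^{-1+\nu_\tau-\nu_t}X)$.
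\item The component $U_j$ contributes $\mu^{-1}\partial_e(\mu B^j)\,\omega^{\nu_e-\nu_j}U^{(\cdot)}$. For spatial $e$ this is $O(\omega^{-1/2-\theta}X)$. For $e\in\{t,\tau\}$ it is $O(\omega^{-1+\nu_t-\nu_j}X)$.
\item The component $U_u$ contributes $\mu^{-1}(\partial_eM)\,\omega^{\nu_e-\nu_u}U^{(\cdot)}$. For $e=u$ this is $\mu^{-1}M_u\Ua$, which appears in \eqref{E:WEQ}. For $e\ne u$ we have $\nu_e-\nu_u\ge\theta$, so it is $O(\omega^{\theta-1}X)$.
\item The component $U$ contributes $O(\omega^{-1+\nu_u}X)$, by \eqref{E:ZJ}.
\item The components $\phi_t,\mu,p$ contribute $O(\omega^{-1+\nu_u+(1-\nu_t)}X)$.
\end{itemize}
Every exponent of $\omega$ in these bounds is at least $\theta-1$. This proves \eqref{E:WEQ}.

\smallskip\noindent
\underline{\textbf{Proof of \eqref{E:TTERM}}}: Write $\partial^\alpha=\partial^\beta\partial_t$. By \eqref{E:EIKONAL} and Lemma~\ref{L:CHAIN},
\[
\pa=\omega^{\nu_t-1}Z^\beta[\lambda(U,p)]=O(\omega^\theta X).
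\]
Now use $\omega|V|\le3G$.

\smallskip\noindent
\underline{\textbf{Proof of \eqref{E:UTERM}}}: Differentiating $M\Pi=0$ in $u$ and multiplying on the left by $\Pi$ gives $\Pi M_u\Pi=0$. Since $S\Pi$ is symmetric, it follows that
\[
\big|\langle SM_u\Ua,\Wa\rangle\big|\lesssim\big(|\Pi^\perp\Ua|+|\Pi^\perp\Wa|\big)X .
\]
Next, $\Pi^\perp\Wa=\Pi^\perp\Ua-\omega z\pa$, where $\omega|z|\lesssim\mu$. Also $|\Pi^\perp\Ua|\lesssim|M\Ua|$. It therefore suffices to prove that $|M\Ua|\lesssim\mu\,\omega^{\theta-1}X$.

Write $\partial^\alpha=\partial^\beta\partial_u$, apply \eqref{E:CHAIN1} to $\mathcal N(J)=0$, and multiply by $\omega^{\nu_u}$. By \eqref{E:NPRIME}, \eqref{E:SHIFT} and \eqref{E:ZJ},
\[
|M\Ua|\lesssim\big(\mu\,\omega^{\nu_u-\nu_t}+\omega^{\nu_u}+\omega^{\nu_u+1-\nu_t}+\omega^{2\nu_u-\nu_t}\big)X .
\]
The four terms come from $(U_t,\nabla_yU)$, from $U$, from $(\phi_t,\mu,p)$, and from the remainder. Their sum is $\lesssim(\mu\,\omega^{\theta-1/2}+\omega^{3\theta})X\lesssim\mu\,\omega^{\theta-1}X$.
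\end{proof}

For the low-order estimates, write $|f|_s^2:=\sum_{1\le|\alpha|\le s}|\partial^\alpha f|^2$.

\begin{lemma}[\textbf{The commuted equations at low order}]\label{L:LOWCOMMUTED}
For $1\le|\alpha|\le s$,
\[
|\partial_t\partial^\alpha q|+|(\mu\partial_t+\Mt\partial_u)\partial^\alpha z|\lesssim|q|_s+|z|_s+|\nabla_yq|_s+\mu|\nabla_yz|_s .
\]
\end{lemma}

\begin{proof}
Apply $\partial^\alpha$ to the equations of Lemma~\ref{L:TAME}. Apart from the left sides above, the only terms with $|\alpha|+1$ derivatives on one factor are $f^j\partial_j\partial^\alpha q$ and $\mu\tilde f^j\partial_j\partial^\alpha z$. Every other term is a product of derivatives of $w$ of orders between $1$ and $s$, with total order at most $s+1$. All factors but one have order at most $(s+1)/2$, so they are bounded by \eqref{E:LOWBOUNDS}.
\end{proof}

\section{Energy estimates and improvement of the bootstrap assumptions}\label{S:ENERGY}

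\subsection{The top-order estimate}

\begin{proposition}[\textbf{The top-order estimate}]\label{P:TOP}
Under \eqref{E:BA} alone, $E\le\omega^{2\gamma}$ on $[t_0,t_1]$.
\end{proposition}

\begin{proof}
We first work on a subinterval $[t_0,t']$ on which \eqref{E:AUX} holds. Apply \eqref{E:ID1} to $\Wa$ and \eqref{E:ID2} to $\pa$, and insert \eqref{E:PHIEQ}--\eqref{E:WEQ}.

By \eqref{E:CARTESIAN} and \eqref{E:LOWBOUNDS}, $|DU|\le C_\star|V|+C$. Hence, by \eqref{E:OMEGA}, the matrix $\mathcal C$ and the zeroth-order coefficients in \eqref{E:ID1}--\eqref{E:ID2} are bounded by $C_\star\omega^{-1}+C$. Also $|\Ua|\le|\Wa|+3G|\pa|$. So these terms, together with the term $\omega^{-1}\lambda_U\cdot\Ua$, contribute at most $(C_\star\omega^{-1}+C)E_\alpha$. By \eqref{E:TTERM} and \eqref{E:OMEGA},
\[
-2\alpha_t\frac{\mu_t}{\mu}\langle S\Ua,\Wa\rangle\le\frac{2\alpha_t}{\omega}\langle S\Wa,\Wa\rangle+C\omega^{\theta-1}X^2 .
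\]
The term containing $M_u$ is controlled by \eqref{E:UTERM}. The first terms on the right of \eqref{E:PHIEQ}--\eqref{E:WEQ} contribute at most $(2-2\wt\alpha)\omega^{-1}E_\alpha$. Using $\wt\alpha-\alpha_t\ge\theta|\alpha|$ and \eqref{E:X}, we obtain
\begin{equation}\label{E:TOPONE}
\frac{d}{dt}E_\alpha\le\frac{C_\star-2\theta|\alpha|}{\omega}E_\alpha+C\omega^{\theta-1}(E+\omega^{2\gamma}).
\end{equation}
Here $C_\star$ does not depend on $\alpha$, $k_0$, $s$ or $N$, so the choice \eqref{E:NUMBERS} is legitimate. Summing over $\alpha$ and using $2\theta k_0\ge C_\star+2\gamma$ gives
\begin{equation}\label{E:TOPTWO}
\frac{d}{dt}\big(\omega^{-2\gamma}E\big)\le C\omega^{\theta-1}\big(1+\omega^{-2\gamma}E\big).
\end{equation}

At time $t_0$, \eqref{E:CAUCHY} and \eqref{E:OMEGA} give $E\lesssim\omega^{k_0-2}$, so $\omega^{-2\gamma}E\lesssim\delta^4$. Since $\int_{t_0}^{t_1}\omega^{\theta-1}dt\lesssim\delta^\theta$, Gronwall's inequality yields $\omega^{-2\gamma}E\lesssim\delta^\theta$ on $[t_0,t']$. This improves \eqref{E:AUX}, and the proposition follows by continuity in $t'$.
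\end{proof}

\subsection{Interpolation}

\begin{lemma}[\textbf{The cost of a $y$-derivative}]\label{L:INTERP}
Let $1\le|\alpha|\le s$, let $f$ be a component of $\partial^\alpha w$, and let $\varrho=1$ or $\varrho=\mu$. Then for each $j$,
\[
\|\varrho^{1/2}\partial_jf\|\lesssim\omega^{-2/3}\big(1+\|\varrho^{1/2}f\|\big).
\]
\end{lemma}

\begin{proof}
Put $K:=48s$ and $m_i:=\omega^{2i/3}\|\varrho^{1/2}\partial_j^if\|$. Write $\partial^\beta=\partial_j^K\partial^\alpha$, so that $k_0\le|\beta|\le N-1$. By \eqref{E:CHAIN1}, \eqref{E:ZJ}, \eqref{E:X} and Prop.~\ref{P:TOP},
\[
\|Z^\beta w\|\lesssim\omega^{-\nu_t}\|X\|\lesssim1 .
\]
Since $\frac23-\nu_j=\theta$ and $\wt\alpha\le2s$, we get $m_K\lesssim\omega^{K\theta-2s}=1$.

Integration by parts in $y^j$ and \eqref{E:GLAESER} give
\[
m_i^2\le m_{i-1}(m_{i+1}+\eta m_i),\qquad\eta:=C\omega^{1/6}.
\]
We may assume that $K\eta\le1$. If $m_i>0$ and $m_i\ge rm_{i-1}$, this inequality implies $m_{i+1}\ge(r-\eta)m_i$. So if $m_1>2m_0$, then $m_1\le m_2\le\dots\le m_K$ by induction. In every case $m_1\le2m_0+m_K$.
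\end{proof}

\subsection{A multiplier for the remaining families}
This is the only step that uses (S3).

\begin{lemma}[\textbf{The multiplier}]\label{L:MULT}
There is a constant $C_1$ with the following property. For every $\Gamma>0$ there is $C_\Gamma$ such that, if $\delta$ is small depending on $\Gamma$, there are a function $\chi(u,y)$ and a matrix $Q$ as in Prop.~\ref{P:IDENTITIES} satisfying
\begin{gather*}
C_\Gamma^{-1}\le\chi\le C_\Gamma,\qquad Q\ge C_1^{-1}\chi I,\qquad|Q|+|\partial_t(\mu Q)|\le C_1\chi,\\
\partial_u(Q\Mt)\le\chi\,(C_\Gamma\,\mu-\Gamma)I .
\end{gather*}
\end{lemma}

\begin{proof}
For $\ell>0$ put
\[
b(\ell):=\inf_{u,y}\int_u^{u+\ell}\bar\mu(\bar T,u',y)\,du'.
\]
By (S1), $b(\ell)>0$ for large $\ell$. If $\bar{\mathcal B}$ contains no segment, then (S1) and compactness give $b(\ell)>0$ for every $\ell$. When $b(\ell)>0$, define $\psi(u,y)$ by $\psi(0,y)=0$ and
\[
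\partial_u\psi=1-\frac{\ell\,\bar\mu(\bar T,u,y)}{\int_{i\ell}^{(i+1)\ell}\bar\mu(\bar T,u',y)\,du'}\qquad\text{for }i\ell<u<(i+1)\ell,\ i\in\mathbb Z .
\]
Then $\psi$ is Lipschitz in $u$ and vanishes at $u=i\ell$. By this and \eqref{E:CLOSE}, for $\delta$ small depending on $\ell$,
\begin{equation}\label{E:PSI}
|\psi|\le\ell,\qquad\partial_u\psi\ge\frac12-\frac{\ell}{b(\ell)}\,\mu .
\end{equation}

Suppose that $\lambda$ is not extreme. Choose $c>0$ so that the eigenvalues of $c\Mt$ lie in $[-\frac12,\frac12]$ on $\mathcal K$, and take
\[
\chi:=1,\qquad Q:=S\big(I-c\,\ell^{-1}\psi\Mt\big).
\]
Both $Q$ and $Q\Mt$ are symmetric, and $\frac12S\le Q\le\frac32S$. Moreover,
\[
\partial_u(Q\Mt)=-c\,\ell^{-1}(\partial_u\psi)S\Mt^2+O(1),
\]
where $O(1)$ is uniform in $\ell$. The matrix $S\Mt^2$ is uniformly positive definite. By \eqref{E:PSI}, it suffices to take $\ell$ small depending on $\Gamma$.

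Suppose that $\lambda$ is extreme. Fix one $\ell$ with $b(\ell)>0$, and take $\chi:=\exp(-\varsigma\Gamma'\psi)$ and $Q:=\chi S$. Then
\[
\partial_u(Q\Mt)=\chi\big\{-\Gamma'(\partial_u\psi)\,\varsigma S\Mt+O(1)\big\},
\]
where $O(1)$ is uniform in $\Gamma'$. The matrix $\varsigma S\Mt$ is uniformly positive definite, so it suffices to take $\Gamma'$ large.

In both cases $\psi$ does not depend on $t$, so the bound on $\partial_t(\mu Q)$ follows from \eqref{E:LOWBOUNDS}.
\end{proof}

\subsection{The low-order estimate}

\begin{proposition}[\textbf{The low-order estimate}]\label{P:LOW}
For $1\le|\alpha|\le s$, we have $\|\partial^\alpha q\|\lesssim1$ and $\|\partial^\alpha z\|\lesssim\omega^{-3/4}$.
\end{proposition}

\begin{proof}
With $Q$ from Lemma~\ref{L:MULT}, set
\[
\mathcal E_q:=\int|q|_s^2,\qquad\mathcal E_z:=\sum_{1\le|\alpha|\le s}\int\mu\langle Q\partial^\alpha z,\partial^\alpha z\rangle,\qquad\mathcal F:=\int|z|_s^2 .
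\]
By \eqref{E:ID3} and Lemmas~\ref{L:LOWCOMMUTED} and \ref{L:MULT},
\[
\frac{d}{dt}\mathcal E_z\le\int\chi\Big\{(C_\Gamma\mu-\Gamma+C_2)|z|_s^2+C_2|z|_s\big(|q|_s+|\nabla_yq|_s+\mu|\nabla_yz|_s\big)\Big\},
\]
where $C_2$ does not depend on $\Gamma$. Fix $\Gamma:=C_2+2$. From now on constants may depend on $\Gamma$, so that $\mathcal E_z\approx\int\mu|z|_s^2$. Lemma~\ref{L:INTERP} gives
\[
\int|\nabla_yq|_s^2\lesssim\omega^{-4/3}(1+\mathcal E_q),\qquad\int\mu|\nabla_yz|_s^2\lesssim\omega^{-4/3}(1+\mathcal E_z).
\]
We apply Young's inequality to the terms containing $q$, and the Cauchy--Schwarz inequality with weight $\mu$ to the last term. For some $c>0$, this yields
\begin{equation}\label{E:EZ}
\frac{d}{dt}\mathcal E_z+c\,\mathcal F\le C\omega^{-4/3}(1+\mathcal E_q)+C\omega^{-2/3}(1+\mathcal E_z).
\end{equation}
Lemma~\ref{L:LOWCOMMUTED} and the same two bounds also give
\begin{equation}\label{E:EQ}
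\frac{d}{dt}\mathcal E_q\le C\mathcal E_q^{1/2}\Big\{\mathcal F^{1/2}+\omega^{-2/3}\big(1+\mathcal E_q^{1/2}+\mathcal E_z^{1/2}\big)\Big\}.
\end{equation}

Put $\mathcal E:=1+\mathcal E_q+\omega^{1/2}\mathcal E_z$. We add \eqref{E:EQ} to $\omega^{1/2}$ times \eqref{E:EZ}. We use that $\omega$ is decreasing, that $\mathcal E_z\le\omega^{-1/2}\mathcal E$, and that
\[
C\mathcal E_q^{1/2}\mathcal F^{1/2}\le c\,\omega^{1/2}\mathcal F+C'\omega^{-1/2}\mathcal E_q .
\]
The result is
\[
\frac{d}{dt}\mathcal E\lesssim\big(\omega^{-1/2}+\omega^{-5/6}+\omega^{-11/12}\big)\mathcal E .
\]
All three exponents exceed $-1$, and $\mathcal E(t_0)\lesssim1$ by \eqref{E:CAUCHY}. Hence $\mathcal E\lesssim1$. Finally, $\mathcal F\lesssim\omega^{-1}\mathcal E_z\lesssim\omega^{-3/2}$.
\end{proof}

\begin{corollary}[\textbf{Improvement of the bootstrap assumptions}]\label{C:IMPROVE}
On $[t_0,t_1]$, $(U,p)$ stays in a fixed compact subset of the interior of $\mathcal K$, and
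\[
\sum_{|\alpha|\le s-2}\|\partial^\alpha J(t)-\partial^\alpha J(t_0)\|\lesssim\delta^{1/4}.
\]
\end{corollary}

\begin{proof}
The first claim follows from \eqref{E:CLOSE}. Since $J$ is a smooth function of $(w,\nabla_yU)$, Prop.~\ref{P:LOW}, \eqref{E:LOWBOUNDS} and the chain rule give $\|\partial^\alpha J\|\lesssim\omega^{-3/4}$ for $1\le|\alpha|\le s-1$. Integrate in time.
\end{proof}

\section{A continuation criterion}\label{S:CONT}

\begin{proposition}[\textbf{Continuation criterion}]\label{P:CONT}
Let $(U,\phi)$ be a solution from Lemma~\ref{L:LOCAL} that is nonsingular on $[0,T)$, with $T<\infty$. Suppose that on $[0,T)\times\Sigma$ the pair $(U,p)$ stays in a compact subset of $\mathcal O$, that $J$ and its first derivatives are bounded, and that $\inf\mu>0$. Then the solution extends as a nonsingular solution beyond $T$.
\end{proposition}

\begin{proof}
By \eqref{E:CARTESIAN}, the unknown $(U,\nabla U,\xi)$ from the proof of Lemma~\ref{L:LOCAL} is uniformly Lipschitz in Cartesian coordinates and stays in a compact subset of its state space. The continuation principle quoted there applies.
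\end{proof}

\section{The main theorem}\label{S:MAIN}

\subsection{Statement and proof}

\begin{theorem}[\textbf{Stable shock formation}]\label{T:MAIN}
Let \eqref{E:SYSTEM} and $\lambda$ be as in Sect.~\ref{S:SETUP}. Let $(\bar U,\bar\phi)$ be a smooth shock, let $\mathcal K$ and $G$ be as in Subsect.~\ref{SS:REFERENCE}, and let $k\ge1$. There is an integer $\Nd$, depending only on $n$, $k$, the system, $\mathcal K$ and $G$, and there are constants $\epsilon_0,C>0$, such that the following holds. Let $U_0$ belong to
\[
\mathscr I:=\big\{U_0\in\bar U_0+H^\infty(\Sigma)\ :\ \|U_0-\bar U_0\|_{H^{\Nd}}<\epsilon_0\big\},
\]
let $U$ solve \eqref{E:SYSTEM} with data $U_0$, and let $\phi$ solve \eqref{E:EIKONAL} with $\phi|_{t=0}=\bar\phi|_{t=0}$.

\smallskip\noindent
\underline{\textbf{I) Regularity up to the shock}}. The classical lifespan $T$ of $U$ is finite, and $(U,\phi)$ is nonsingular on $[0,T)$. As a function of $(t,u,y)$, $J$ extends to $[0,T]\times\Sigma$ with $\|J\|_{C^k}\le C$. Properties \textup{(S1)} and \textup{(S2)} hold, and
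\begin{equation}\label{E:MURATE}
C^{-1}(T-t)\le\min_\Sigma\mu(t,\cdot)\le C(T-t).
\end{equation}

\noindent
\underline{\textbf{II) Description of the blowup}}. For $t<T$,
\[
\frac{C^{-1}}{T-t}\le\|DU(t)\|_{L^\infty}\le\frac{C}{T-t},\qquad\text{and}\qquad\frac{C^{-1}}{\mu}\le|D_xU|\le\frac C\mu\quad\text{wherever }\mu\le C^{-1}.
\]
In contrast, $U$, its derivatives $U_t,\nabla_yU$ tangent to the characteristics, and $\Pi^\perp DU$ are bounded by $C$.

\smallskip\noindent
\underline{\textbf{III) Lipschitz dependence}}. If $U_0'\in\mathscr I$ is a second datum, for instance $\bar U_0$, then
\[
|T-T'|+\|J-J'\|_{C^k([0,\min(T,T')]\times\Sigma)}\le C\|U_0-U_0'\|_{H^{\Nd}} .
\]

\noindent
\underline{\textbf{IV) Smoothness}}. If $(U,\phi)$ satisfies \textup{(S3)}, then it is itself a smooth shock. This is so for all $U_0\in\mathscr I$ if $\lambda$ is extreme, or if at each point of $\bar{\mathcal B}$ one of $\partial_u\bar\mu,\dots,\partial_u^k\bar\mu$ is nonzero at time $\bar T$.
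\end{theorem}

\begin{proof}
Fix $\delta$ so small that the results of Sects.~\ref{S:POINTWISE}--\ref{S:ENERGY} hold and Cor.~\ref{C:IMPROVE} strictly improves \eqref{E:BA}. Take $\Nd$ and $\epsilon_0$ from Lemma~\ref{L:LOCAL}, and consider any family \eqref{E:DATA} allowed there. From now on constants may depend on $\delta$ and $\epsilon_0$. On $[0,t_0]$, the required bounds follow from Lemma~\ref{L:LOCAL}.

\smallskip\noindent
\underline{\textbf{Proof of I)}}: Fix $\tau$, and let $T$ be the supremum of the times $t_1$ for which the bootstrap assumptions hold. Then $T>t_0$ by continuity, and $T<\infty$ by Lemma~\ref{L:SHORT}. Suppose that $\mu$ had a positive lower bound on $[0,T)\times\Sigma$. Then \eqref{E:LOWBOUNDS} and Prop.~\ref{P:CONT} would extend the solution beyond $T$. By Cor.~\ref{C:IMPROVE}, \eqref{E:BA} would continue to hold for a short time, contradicting the definition of $T$. Hence $\inf\mu=0$.

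By \eqref{E:LOWBOUNDS}, the derivatives of $J$ of order at most $k+1$ are bounded, so $J$ has the stated extension. Properties (S1) and (S2) follow from \eqref{E:CLOSE} and \eqref{E:SIGN}. The upper bound in \eqref{E:MURATE} holds because $\mu_t$ is bounded and $\mu$ vanishes somewhere at time $T$. The lower bound follows from $\mu\gtrsim\omega\ge t_1-t$ on letting $t_1\uparrow T$. Part II) shows that $T$ is the classical lifespan.

\smallskip\noindent
\underline{\textbf{Proof of II)}}: Where $\mu\le\kappa$ and $t\ge t_0$, \eqref{E:SIGN}, \eqref{E:MU} and \eqref{E:GLAESER} give
\[
\kappa\le|\mu_t|\lesssim|U_u|+\mu^{1/2}.
\]
So $|U_u|\approx1$ where $\mu$ is small. The two-sided bounds now follow from \eqref{E:CARTESIAN} and \eqref{E:MURATE}. Finally,
\[
\Pi^\perp D_xU=z,\qquad\Pi^\perp D_tU=\Pi^\perp U_t-\lambda z,\qquad\Pi^\perp D_jU=\Pi^\perp U_j-p_jz
\]
are smooth functions of $J$, by Lemma~\ref{L:TAME}.

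\smallskip\noindent
\underline{\textbf{Proof of III)}}: Assume $U_0'\ne U_0$. Put
\[
\tau_1:=\frac{\|U_0'-U_0\|_{H^{\Nd}}}{2\epsilon_0}<1,\qquad g:=\frac{U_0'-U_0}{\tau_1},
\]
so that the family \eqref{E:DATA} passes through $U_0$ at $\tau=0$ and through $U_0'$ at $\tau=\tau_1$. Let $T^\tau$ be the lifespans, and let $T_-$ be their infimum over $[0,\tau_1]$. The bounds \eqref{E:CAUCHY} and \eqref{E:LOWBOUNDS} include $\tau$-derivatives. Hence, for $t<T_-$, $\tau,\tau'\in[0,\tau_1]$ and $|\alpha|\le k$,
\begin{equation}\label{E:LIP}
|\partial^\alpha J^\tau-\partial^\alpha J^{\tau'}|\lesssim\tau_1 .
\end{equation}
With \eqref{E:MURATE}, this gives $T^{\tau'}-t\lesssim(T^\tau-t)+\tau_1$. Letting $t\uparrow T_-$ and taking the infimum over $\tau$, we find that $0\le T^{\tau'}-T_-\lesssim\tau_1$. In particular $|T-T'|\lesssim\tau_1$. The remaining interval $[T_-,\min(T,T')]$ has length $O(\tau_1)$, and $\partial_t\partial^\alpha J$ is bounded on it for both solutions. So \eqref{E:LIP} extends to that interval for $\tau=0$ and $\tau'=\tau_1$.

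\smallskip\noindent
\underline{\textbf{Proof of IV)}}: Take $g=0$, and let constants depend on the solution and on the order of differentiation. As $t_1\uparrow T$ we have $\sigma\to0$. So Lemma~\ref{L:OMEGA} and Prop.~\ref{P:TOP} hold on $[t_0,T)$ with $\omega=T-t$.

We first raise $N$. If $E\lesssim\omega^{2\gamma}$ for some $N$, then the bound of Lemma~\ref{L:MID} holds for $|\beta|\le(N+1)/2$. This is all that is needed to derive \eqref{E:TOPTWO} with $N+1$ in place of $N$, because $C_\star$ does not depend on $N$. By Gronwall's inequality and induction, $E\lesssim\omega^{2\gamma}$ for every $N$.

We next raise $s$. If \eqref{E:LOWBOUNDS} holds for some $s$, then the derivatives of $w$ of order at most $(s+2)/2$ are bounded. So Lemma~\ref{L:LOWCOMMUTED} holds with $s+1$ in place of $s$. On a sufficiently short interval $[T-\delta',T)$, so does Lemma~\ref{L:INTERP}. Lemma~\ref{L:MULT} holds there for the required $\Gamma$, if we build $\psi$ from $\mu(T,\cdot)$ and use (S3) for $(U,\phi)$. The proofs of Prop.~\ref{P:LOW} and Cor.~\ref{C:IMPROVE} then give \eqref{E:LOWBOUNDS} for $s+1$. By induction, all derivatives of $J$ of positive order are bounded in $L^2$ up to time $T$. Thus $(U,\phi)$ is regular on $[0,T]$.

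Finally, the condition on $\partial_u^i\bar\mu$ implies that $\sum_{i=0}^k|\partial_u^i\bar\mu(\bar T,\cdot)|$ has a positive lower bound. By \eqref{E:CLOSE}, so does $\sum_{i=0}^k|\partial_u^i\mu(T,\cdot)|$ if $\delta$ was chosen small. Then $\mathcal B$ contains no segment.
\end{proof}

\subsection{Applications}

\begin{corollary}[\textbf{Simple plane waves}]\label{C:SIMPLE}
Let $\bar U(u)$ be smooth and constant near $\pm\infty$, with $(\bar U,0)\in\mathcal O$, $F(\bar U)=0$ and $M(\bar U,0)\bar U'=0$. Put $\Lambda(u):=\lambda(\bar U(u),0)$, and suppose that $\min\Lambda'<0$. If $\lambda$ is not extreme, suppose also that $\Lambda'$ is not equal to its minimum on any interval. Then Theorem~\ref{T:MAIN} applies, with $\bar U_0=\bar U(x)$ and $\bar T=|\min\Lambda'|^{-1}$.
\end{corollary}

\begin{proof}
The pair $(\bar U(u),\,u+t\Lambda(u))$ solves \eqref{E:GEO}--\eqref{E:EIKONAL}, with $\bar\mu=1+t\Lambda'$. Hence $\bar{\mathcal B}=\{\Lambda'=\min\Lambda'\}\times\T^{n-1}$, and (S1)--(S3) hold.
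\end{proof}

A simple eigenvalue stays simple and smooth on an open set, so Theorem~\ref{T:ROUGH} follows. For Theorem~\ref{T:VERYROUGH}, let $r$ be the unit eigenvector, and suppose that $\lambda_U\cdot r\ne0$ at a state $U_*$. The integral curve of $r$ through $U_*$ can be parametrized by $\lambda$. Thus $\Lambda-\lambda(U_*,0)$ can be any small function in $C_c^\infty(\R)$, and we choose one whose derivative attains its minimum at a single point. Since $|\bar U'|/|\Lambda'|=|\lambda_U\cdot r|^{-1}$, the number of derivatives $\Nd$ does not depend on this choice.

\begin{remark}[\textbf{Examples}]\label{R:EXAMPLES}
For \eqref{E:SPECK} with $L^0=1$, take $U=(\Psi,v)$ and let $\lambda$ be the speed of the transport equation. We need only that $A^0$ be positive definite and that $A^1-L^1A^0$ be \emph{invertible} along the wave; in \cite{Speck} the latter matrix is negative definite. Here $\Pi^\perp DU=(0,Dv)$, so part II) says that $D\Psi$ blows up while $Dv$ stays bounded.

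The equations of ideal compressible magnetohydrodynamics are symmetrizable away from vacuum, in a form that propagates the divergence constraint on the magnetic field. Cor.~\ref{C:SIMPLE} applies to fast and slow magnetosonic waves along which the speed is simple. These plane waves satisfy the constraint, so we obtain relatively open sets of constrained data that form shocks. The slow speed is intermediate.
\end{remark}

For the last application, let $\Psi=(\Psi_1,\dots,\Psi_d)$, let $g_I(\Psi)$ be smooth Lorentzian metrics, and put $h_I:=|\det g_I|^{1/2}g_I^{-1}$. The index $0$ refers to $t$, the index $1$ refers to $x$, and $a,b$ run over all $n$ spatial directions. Assume that $h_I^{00}<0$ and that $(h_I^{ab})$ is positive definite at $\Psi=0$. The speeds of $g_I$ in the $x$ direction are the two roots of $h_I^{00}\lambda^2-2h_I^{01}\lambda+h_I^{11}=0$, which are distinct and nonzero.

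\begin{corollary}[\textbf{Fully coupled wave equations with different metrics}]\label{C:WAVES}
Let $\lambda(\Psi)$ be one of the speeds of $g_1$. Suppose that at $\Psi=0$ it differs from the speeds of $g_2,\dots,g_d$, and that $\partial\lambda/\partial\Psi_1\ne0$. Then the system
\begin{equation}\label{E:WAVES}
\square_{g_I(\Psi)}\Psi_I=0,\qquad I=1,\dots,d,
\end{equation}
has a plane wave solution with the following property, for some $N$ and every $R$. Each smooth perturbation of its data that is supported in $\{|x|\le R\}$ and sufficiently small in $H^{N+1}\times H^N$ leads to blowup of $D\Psi_1$ in finite time, while $\Psi$ and $D\Psi_2,\dots,D\Psi_d$ stay bounded.
\end{corollary}

\begin{proof}
Introduce vectors $Y_I$, and consider the first-order system for $U=(\Psi_I,Y_I)_{I\le d}$ given by
\begin{equation}\label{E:FIRSTORDER}
h_I^{0\beta}D_\beta\Psi_I+D_aY_I^a=0,\qquad D_tY_I^a-h_I^{a\beta}D_\beta\Psi_I=0,
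\end{equation}
with no sum over $I$. Applying $D_t$ to the first equation and using the second gives \eqref{E:WAVES}.

Freeze the coefficients, drop the index $I$, and put $\tilde Y^a:=Y^a-h^{a0}\Psi$. Each block becomes
\[
|h^{00}|D_t\Psi-2h^{0a}D_a\Psi-D_a\tilde Y^a=0,\qquad k_{ab}D_t\tilde Y^b-D_a\Psi=0,
\]
where $(k_{ab})=(h^{ab})^{-1}$. This is symmetric hyperbolic, so \eqref{E:FIRSTORDER} has a smooth symmetrizer. The speeds of the $I$-th block are those of $g_I$, together with $0$. Hence $\lambda$ is simple. Its eigenvector lies in the first block and has a nonzero $\Psi_1$-component, so $\lambda$ is genuinely nonlinear. We apply Cor.~\ref{C:SIMPLE} to a small compactly supported profile $(\bar\Psi,\bar Y)$, chosen as above, and take $N=\Nd$. Part II) of Theorem~\ref{T:MAIN} gives the stated behavior for solutions of \eqref{E:FIRSTORDER}.

It remains to produce data for $Y$. Enlarge $R$ so that the profile is supported in $\{|x|\le R\}$. Given perturbed data for \eqref{E:WAVES}, the function
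\[
f_I:=\big(-h_I^{0\beta}D_\beta\Psi_I-D_a\bar Y_I^a\big)\big|_{t=0}
\]
is small in $H^N$ and supported in $\{|x|\le R\}$. Let $\zeta(x)$ be smooth, equal to $1$ for $x\le R'$ and to $0$ for $x\ge R'+1$. At $t=0$, take $Y_I^1:=\bar Y_I^1+\zeta\int_{-\infty}^xf_I\,dx'$, and leave the other components of $\bar Y_I$ unchanged. This is a small perturbation in $H^N$, and the resulting $\Psi$ has the prescribed data for $x\le R'$.

Fix $R'$ large in terms of $R$, $\bar T$ and the speeds. By finite speed of propagation for \eqref{E:WAVES}, $\Psi$ vanishes near $x=(R+R')/2$ for $t<T$, and the blowup points lie to the left of this hypersurface. Replacing $\Psi$ by $0$ to its right gives the solution of \eqref{E:WAVES} with the prescribed data.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS22} L.~Abbrescia and J.~Speck, \emph{The emergence of the singular boundary from the crease in 3D compressible Euler flow}, arXiv:2207.07107.

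\bibitem{AS26} L.~Abbrescia and J.~Speck, \emph{The emergence of the Cauchy horizon from the crease for 3D compressible Euler flow}, arXiv:2609.03101.

\bibitem{Alinhac89} S.~Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations \textbf{14} (1989).

\bibitem{Alinhac95} S.~Alinhac, \emph{Explosion g\'eom\'etrique pour des syst\`emes quasi-lin\'eaires}, Amer. J. Math. \textbf{117} (1995).

\bibitem{Alinhac99} S.~Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. \textbf{149} (1999).

\bibitem{ACY} X.~An, H.~Chen and S.~Yin, \emph{Low regularity ill-posedness and shock formation for 3D ideal compressible MHD}, arXiv:2110.10647.

\bibitem{ACG} J.~Anderson, S.~Chaturvedi and C.~Graham, \emph{Shock formation in 1D conservation laws I: Inviscid structure}, arXiv:2506.17148.

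\bibitem{BSV} T.~Buckmaster, S.~Shkoller and V.~Vicol, \emph{Formation of point shocks for 3D compressible Euler}, Comm. Pure Appl. Math. \textbf{76} (2023).

\bibitem{Chr} D.~Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, EMS Monographs in Mathematics, 2007.

\bibitem{CP} D.~Christodoulou and D.~R.~Perez, \emph{On the formation of shocks of electromagnetic plane waves in non-linear crystals}, J. Math. Phys. \textbf{57} (2016).

\bibitem{Glaeser} G.~Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier \textbf{13} (1963).

\bibitem{John} F.~John, \emph{Formation of singularities in one-dimensional nonlinear wave propagation}, Comm. Pure Appl. Math. \textbf{27} (1974).

\bibitem{Kato} T.~Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. \textbf{58} (1975).

\bibitem{KWYY} S.~Klainerman, Q.~Wang, S.~Yang and P.~Yu, \emph{Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843.

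\bibitem{Lax} P.~D.~Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. \textbf{5} (1964).

\bibitem{LS18} J.~Luk and J.~Speck, \emph{Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity}, Invent. Math. \textbf{214} (2018).

\bibitem{LS24} J.~Luk and J.~Speck, \emph{The stability of simple plane-symmetric shock formation for three-dimensional compressible Euler flow with vorticity and entropy}, Anal. PDE \textbf{17} (2024).

\bibitem{Majda} A.~Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem{Rauch} J.~Rauch, \emph{BV estimates fail for most quasilinear hyperbolic systems in dimensions greater than one}, Comm. Math. Phys. \textbf{106} (1986).

\bibitem{SV} S.~Shkoller and V.~Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, Invent. Math. \textbf{237} (2024).

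\bibitem{Sideris} T.~Sideris, \emph{Formation of singularities in solutions to nonlinear hyperbolic equations}, Arch. Rational Mech. Anal. \textbf{86} (1984).

\bibitem{Speck2} J.~Speck, \emph{Shock formation for 2D quasilinear wave systems featuring multiple speeds: blowup for the fastest wave, with non-trivial interactions up to the singularity}, Ann. PDE \textbf{4} (2018).

\bibitem{Speck} J.~Speck, \emph{Multidimensional nonlinear geometric optics for transport operators with applications to stable shock formation}, Pure Appl. Anal. \textbf{1} (2019); arXiv:1709.04509.

\bibitem{SHLW} J.~Speck, G.~Holzegel, J.~Luk and W.~Wong, \emph{Stable shock formation for nearly simple outgoing plane symmetric waves}, Ann. PDE \textbf{2} (2016).

\end{thebibliography}

\end{document}
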